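\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\bf{Theorem}}[section]
\newtheorem{proposition}[theorem]{\bf{Proposition}}
\newtheorem{lemma}[theorem]{\bf{Lemma}}
\newtheorem{remark}[theorem]{\bf{Remark}}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfl}{\mathfrak{l}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\mca}{\mathcal{A}}
\newcommand{\mcq}{\mathcal{Q}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\PGL}{\mathrm{PGL}}
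\newcommand{\Res}{\mathrm{Res}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mrn}{\mathrm{N}}

\begin{document}

\title{Existence of discrete series for $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, let $\theta$ be an involution of $G$ and let $H$ be its group of fixed points. We prove that $L^{2}(G/H)$ has an irreducible subrepresentation if and only if the centre of $G$ contains no non-trivial split torus inverted by $\theta$. In particular, every semisimple $p$-adic symmetric space has a discrete series. No condition is imposed on $p$ or on ramification. Outside one explicit family related to orthogonal groups, we obtain infinitely many relatively cuspidal representations from $\theta$-selfdual characters attached to anisotropic tori. In that family relatively cuspidal representations may fail to exist, and we show that a twist of the Steinberg representation occurs.
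\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_{p}$, let $\bG$ be a connected reductive group over $F$ and let $\theta$ be an involution of $\bG$ defined over $F$. We write $G=\bG(F)$ and we fix an open subgroup $H$ of finite index in $G^{\theta}$. The closed irreducible subrepresentations of $L^{2}(G/H)$ form the \emph{discrete series} of the symmetric space $G/H$. An irreducible subrepresentation of $\mathcal{C}_{c}^{\infty}(G/H)$ is called \emph{relatively cuspidal}, and its closure belongs to the discrete series. A torus on which $\theta$ acts by inversion is called \emph{$\theta$-split}.

The Plancherel formula of Sakellaridis--Venkatesh \cite{SV} and Delorme \cite{De} builds $L^{2}(G/H)$ out of the discrete series of symmetric spaces of Levi subgroups, but it does not say whether these are empty. This leads to a basic question: \emph{which $p$-adic symmetric spaces have a discrete series?}

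Over the real numbers the answer is the theorem of Flensted-Jensen \cite{FJ} and Oshima--Matsuki \cite{OM}: a semisimple symmetric space has a discrete series if and only if some maximal $\theta$-split torus is compact. This condition often fails. On the other hand, a semisimple $p$-adic group always has a discrete series, namely the Steinberg representation, and it even has supercuspidal representations (see Beuzart-Plessis \cite{BP16}).

For $p$-adic symmetric spaces, the results known to us concern particular families or assume that suitable tori are given. Kato--Takano \cite{KT08} and Smith \cite{Sm} constructed discrete series for several quotients of $\mathrm{GL}_{n}$. Hakim--Murnaghan \cite{HM} studied the distinction of tame supercuspidal representations. Murnaghan \cite{Mu} showed that the distinguished representations attached to certain regular characters of tame tori are relatively cuspidal. For the Steinberg representation, Beuzart-Plessis \cite{BP18} treated Galois pairs, and Wang--Zou \cite{WZ} treated orthogonal subgroups of $\mathrm{GL}_{n}(F)$ for $p\neq2$. The aim of this paper is to answer the question in general. Our main theorem is the following.

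\begin{theorem}\label{Thmmain}
The space $G/H$ has a discrete series if and only if the centre of $\bG$ contains no non-trivial torus which is both $F$-split and $\theta$-split.
\end{theorem}

Thus there is no rank condition over a $p$-adic field. Dividing by the largest $F$-split and $\theta$-split central torus, we also see that every symmetric space has a discrete series modulo the centre.

The proof gives more precise information. We call a quadratic form \emph{quasi-split} if its anisotropic kernel has dimension at most $2$. We call a pair \emph{exceptional} if it is obtained by restriction of scalars from
$$\big(\PGL_{1}(\mca),\ g\mapsto\sigma(g)^{-1}\big),$$
where $\mca$ is a central simple algebra of degree $n\geq3$ with $4\nmid n$, and $\sigma$ is an orthogonal involution of $\mca$ which is not adjoint to a quasi-split quadratic form. By the \emph{factors} of $(\bG,\theta)$ we mean the minimal non-trivial $\theta$-stable normal $F$-subgroups of the adjoint group of $\bG$, each equipped with $\theta$.

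\begin{theorem}\label{Thmcusp}
Assume that the condition of Theorem \ref{Thmmain} holds, that $\theta$ is non-trivial on the adjoint group, and that no factor is exceptional. Then $G/H$ has infinitely many non-isomorphic relatively cuspidal representations.
\end{theorem}

\begin{theorem}\label{Thmst}
If $(\bG,\theta)$ is exceptional, then a twist of the Steinberg representation by a character of order at most $2$ belongs to the discrete series of $G/H$.
\end{theorem}

The two cases are really different. For $p\neq2$, the quotient of $\PGL_{3}(F)$ by an anisotropic $\mathrm{SO}_{3}$ has no relatively cuspidal representation and no compact maximal $\theta$-split torus (Remark \ref{remexample}). So the condition which governs the real case is not necessary here.

Our starting point is the method used by Zou \cite{Zou19} for supercuspidal representations of $\mathrm{GL}_{n}$ and a unitary involution $\tau$, which continues the work of S\'echerre \cite{Se} and Hakim--Murnaghan \cite{HM}. One first places an elliptic element $\beta$, and a character attached to it, in a $\tau$-selfdual position. One then applies the Mackey formula, and a double coset lemma shows that the contributing double cosets come from the centralizer of $\beta$. In \cite{Zou19} this is used to study a given representation. We use it to produce representations.

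Let us outline the paper. Section 2 fixes notation and reduces the theorems to adjoint groups, and section 3 recalls the facts on $\theta$-split tori that we need. In section 4 we start from an anisotropic maximal $\theta$-split torus and attach to it a sequence of $\theta$-selfdual characters of compact open subgroups. The \emph{double coset lemma} shows that each of them occurs in the space of all functions on $G/H$ with finite non-zero multiplicity, and this gives relatively cuspidal representations.

In section 5 we prove the \emph{anisotropic torus theorem}, which says that the required torus exists as soon as no factor is exceptional. It extends Kneser's theorem on anisotropic maximal tori to symmetric spaces. The proof is an induction on the rank, modelled on the Cayley transforms of real groups. In section 6 we deal with the exceptional pairs, by testing invariant functions on the flag variety against suitably chosen apartments.

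We point out the main differences from earlier work. Unlike in \cite{Zou19}, the centralizer of our element need not be compact modulo the centre. It is only compact modulo $H$, and so the representations we obtain need not be supercuspidal. The principle of section 4, that elliptic tori give cusp forms, is familiar from \cite{BP16} and \cite{Mu}, and to our recollection Matringe has adapted the argument of \cite{BP16} to symmetric spaces having suitable tori. We claim no priority for that principle. What is new, to our knowledge, is that the hypothesis on tori can be verified or circumvented in every case. We do not treat local fields of positive characteristic.

\section{Notation and basic definitions}

\subsection{Notation}

Let $\mathfrak{o}$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and let $\Gamma=\mathrm{Gal}(\overline{F}/F)$. We fix a character $\psi$ of $F$ which is trivial on $\mathfrak{o}$ but not on $\varpi^{-1}\mathfrak{o}$. Algebraic groups are written in bold and their groups of $F$-points in italics. All representations are complex.

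We write $\mfg=\mfh\oplus\mfq$ for the decomposition of the Lie algebra into the $1$ and $-1$ eigenspaces of $\theta$, and $B$ for the Killing form. For $g\in G$ we put $\mfh_{g}=\Ad(g)\mfh$ and $\mfq_{g}=\Ad(g)\mfq$. These are the eigenspaces of the involution
$$\theta_{g}=\Ad(g\theta(g)^{-1})\circ\theta.$$

\begin{lemma}\label{lemsym}
The map $g\mapsto g\theta(g)^{-1}$ is a closed embedding of $G/G^{\theta}$ into $G$.
\end{lemma}

\begin{proof}
The group $G$ acts by $g\cdot x=gx\theta(g)^{-1}$ on the closed set $\{x\in G\mid\theta(x)=x^{-1}\}$. A point of this set near $x$ has the form $\exp(Y)x$ with $Y$ small and $\Ad(x)\theta(Y)=-Y$, so it equals $\exp(Y/2)\cdot x$. Hence the orbit maps are open, and every orbit is open and closed.
\end{proof}

\subsection{Quadratic and hermitian forms}\label{subsecforms}

Our reference is \cite{Sc}, chapters 6 and 10. The group $\mcq=F^{\times}/F^{\times2}$ has order $4$ if $p\neq2$ and order at least $8$ if $p=2$. We write $(\cdot,\cdot)$ for the Hilbert symbol and $\mathbb{H}$ for the hyperbolic plane. We use the following facts.

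(1) A non-degenerate binary quadratic form represents at least half of the classes in $\mcq$.

(2) An even-dimensional quadratic form which is not quasi-split has as anisotropic kernel the norm form of the quaternion division algebra. In particular its signed discriminant is trivial.

(3) Over the quaternion division algebra, every non-square of $F$ is the square of a pure quaternion. Hermitian forms are classified by their rank. Skew-hermitian forms are classified by their rank and discriminant, and are isotropic in rank at least $4$.

(4) A central simple $F$-algebra with an $F$-linear involution is $\mathrm{M}_{m}(D)$, where $D$ is $F$ or the quaternion division algebra. An orthogonal involution is adjoint to a symmetric form in the first case and to a skew-hermitian form in the second.

\subsection{Reduction to adjoint groups}

Let $\overline{G}$ be the group of $F$-points of the adjoint group and let $\overline{H}=\overline{G}^{\theta}$.

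\begin{lemma}\label{lemadjoint}
If the condition of Theorem \ref{Thmmain} fails, then $G/H$ has no discrete series. Suppose that it holds. If $\overline{G}/\overline{H}$ has a discrete series, or infinitely many relatively cuspidal representations, then the same is true of $G/H$.
\end{lemma}

\begin{proof}
Let $\nu$ be a non-trivial cocharacter of an $F$-split and $\theta$-split central torus, and let $a=\nu(\varpi)$. Since $a^{k}g\,\theta(a^{k}g)^{-1}=a^{2k}g\theta(g)^{-1}$, the group $a^{\mathbb{Z}}$ acts properly on $G/H$. If $f$ lies in an irreducible subrepresentation of $L^{2}(G/H)$, then $|f|$ is invariant under $a$, so $f=0$.

Now suppose that the condition holds. The group of central elements of $G$ inverted by $\theta$ is then compact. The stabilizer $H'\subset G$ of the base point of $\overline{G}/\overline{H}$ consists of those $g$ for which $g\theta(g)^{-1}$ is central. So $H'/H$ is compact by Lemma \ref{lemsym}. Pull-back therefore embeds $L^{2}(G/H')$ in $L^{2}(G/H)$ and preserves compact supports.

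The image of $G$ in $\overline{G}$ is open, normal and of finite index. Hence $G/H'$ is open and closed in $\overline{G}/\overline{H}$, and an irreducible subrepresentation $\Pi$ of $L^{2}(\overline{G}/\overline{H})$ or of $\mathcal{C}_{c}^{\infty}(\overline{G}/\overline{H})$ is a finite sum of irreducible representations of $G$. Restriction of functions to $G/H'$ is non-zero on $\Pi$, because $\overline{G}$ acts transitively. So it embeds one of the summands. Finally, a given irreducible representation of $G$ occurs in only finitely many $\Pi$ up to isomorphism.
\end{proof}

An adjoint pair is the product of its factors. Each factor on which $\theta\neq1$ is the restriction of scalars, from a finite extension of $F$, of a \emph{basic pair}. Over a base field again denoted by $F$, this means a pair of one of the following kinds:

(I) $\bG=\bG_{1}$ is absolutely simple and $\theta\neq1$;

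(II) $\bG=\Res_{E/F}\bG_{1}$, where $E/F$ is quadratic, $\bG_{1}=\bH_{E}$ for an absolutely simple $F$-group $\bH$, and $\theta$ is the Galois involution;

(III) $\bG=\bG_{1}\times\bG_{1}$ with $\bG_{1}$ absolutely simple, and $\theta$ exchanges the two copies.

\section{Preliminaries on $\theta$-split tori}

In this section $\bG$ is semisimple. A \emph{maximal} $\theta$-split torus always means one which is maximal over $\overline{F}$. Its Lie algebra is called a \emph{Cartan subspace}, and its dimension is the \emph{rank} of the pair.

\begin{proposition}[\cite{KR}, \cite{Ri}, \cite{HW}]\label{Proptori}
Let $\bS$ be a maximal $\theta$-split torus with Lie algebra $\mfc$, and let $\mfl$ be the centralizer of $\mfc$ in $\mfg$.

(1) Over $\overline{F}$, the maximal $\theta$-split tori are conjugate under $(\bG^{\theta})^{\circ}$, and every semisimple element of $\mfq$ lies in a Cartan subspace;

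(2) We have $\mfl\cap\mfq=\mfc$;

(3) The non-zero weights of $\bS$ in $\mfg$ form a root system $\Sigma$, whose Weyl group $W(\Sigma)$ equals $N_{\bG}(\bS)/Z_{\bG}(\bS)$;

(4) Every $\theta$-split $F$-torus is contained in a maximal one defined over $F$;

(5) If $\bG$ has no non-trivial torus which is $F$-split and $\theta$-split, then $\theta$ is trivial on every isotropic $F$-simple normal subgroup (\cite{HW}, Proposition 4.3).
\end{proposition}

We need the following part of Cartan's classification. We identify the types $C_{1}$ and $A_{1}$, $B_{2}$ and $C_{2}$, $D_{3}$ and $A_{3}$.

\begin{proposition}[\cite{He}, chapter X, Table VI]\label{PropCartan}
For a basic pair the root system $\Sigma$ is irreducible. For kinds (II) and (III) it has the type of $\bG_{1}$ and all multiplicities equal $2$. For kind (I) the following holds.

(1) If $\bG$ has type $C$, or has type $A$ with $\theta$ inner, then $\Sigma$ has type $C_{r}$ or $BC_{r}$;

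(2) If $\Sigma$ has type $A_{r}$ with $r\geq2$, or type $E_{6}$, then $\theta$ is outer and $\bG$ has type $A$ or $E_{6}$;

(3) If $\bG$ has type $E_{6}$ and $\theta$ is outer, then either $\bS$ is a maximal torus, or $\Sigma$ has type $A_{2}$ and $\bG^{\theta}$ is the group $F_{4}$.
\end{proposition}

Finally we recall some facts which are special to $p$-adic fields. The first three are due to Kneser (\cite{PR}, Theorems 6.21, 6.4 and 6.5), and the last is read off from the tables of \cite{Ti}.

\begin{proposition}\label{PropKneser}
(1) A semisimple $F$-group has an anisotropic maximal torus;

(2) If it is simply connected, then its first Galois cohomology set is trivial;

(3) An anisotropic absolutely simple group is an inner form of type $A$;

(4) Suppose that an absolutely simple group is neither of type $C$ nor an inner form of type $A$. Then every simple root which is not orthogonal to the highest root is distinguished in its Tits index. In other words, the highest root is orthogonal to the anisotropic kernel.
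\end{proposition}

\section{The $\theta$-selfdual character theorem}

In this section $\bG$ is adjoint, $\theta\neq1$, $H=G^{\theta}$ and $X=G/H$.

\begin{theorem}\label{Thmselfdual}
Suppose that $\bG$ has a maximal $\theta$-split torus $\bS$ which is defined and anisotropic over $F$. Then $X$ has infinitely many non-isomorphic relatively cuspidal representations.
\end{theorem}

Let $\mfc$ be the Lie algebra of $\bS$, let $\bL=Z_{\bG}(\bS)$, and let $\mathfrak{z}$ be the centre of its Lie algebra $\mfl$. The group $N_{\bG}(\bL)/\bL$ is finite. So only finitely many subspaces of $\mathfrak{z}$ arise as the $-1$ eigenspace of $\Ad(\gamma)\circ\theta$ on $\mathfrak{z}$ with $\gamma\in N_{G}(\bL)$. Let $\mfc_{1},\dots,\mfc_{s}$ be those which have the same dimension as $\mfc$ and are different from $\mfc$. We fix $\xi\in\mfc$ lying in no $\mfc_{i}$ and in no root hyperplane.

\subsection{The double coset lemma}

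\begin{lemma}\label{lemdoucos}
There is a neighbourhood $U$ of $\xi$ in $\mfg$ such that the set of $gH\in X$ with $U\cap\mfq_{g}\neq\emptyset$ is relatively compact.
\end{lemma}

\begin{proof}
Let $U_{\mfl}$ be a neighbourhood of $\xi$ in $\mfl$ which meets no $\mfc_{i}$ and on which $\ad(Y)$ is invertible on $\mfg/\mfl$. Let $K$ be a compact open subgroup of $G$. The map $(k,Y)\mapsto\Ad(k)Y$ from $K\times\mfl$ to $\mfg$ is submersive at $(1,\xi)$, so $U=\Ad(K)U_{\mfl}$ is a neighbourhood of $\xi$. Since $K$ is compact, it is enough to consider those $g$ for which $\mfq_{g}$ contains an element $Y\in U_{\mfl}$.

The semisimple part $Y_{s}$ of $Y$ lies in a Cartan subspace $\mfc_{g}$ for $\theta_{g}$, and the centralizer of $Y_{s}$ is contained in $\mfl$. The centralizer of $\mfc_{g}$ has the same dimension as $\mfl$, so it equals $\mfl$. Thus $\theta_{g}$ preserves $\mfl$, and $\gamma=g\theta(g)^{-1}$ normalizes $\bL$. By Proposition \ref{Proptori}.(2),
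$$Y\in\mfl\cap\mfq_{g}=\mfc_{g}\subset\mathfrak{z}.$$
As $Y$ lies in no $\mfc_{i}$, we get $\mfc_{g}=\mfc$.

Both $\theta$ and $\theta_{g}$ therefore act by $-1$ on $\mfc$ and by $1$ on its orthogonal complement in $\mfl$. So $\gamma$ centralizes $\mfl$ and belongs to
$$\{z\in Z(\bL)\mid\theta(z)=z^{-1}\}.$$
This group has identity component $\bS$, so its $F$-points form a compact group. We conclude by Lemma \ref{lemsym}.
\end{proof}

\subsection{The selfdual characters}

Fix a $\theta$-stable $\mathfrak{o}$-lattice $\Lambda$ in $\mfg$, and let $\Lambda^{\vee}$ be its dual with respect to $B$. For $m$ large, $K_{m}=\exp(p^{2m}\Lambda)$ is a $\theta$-stable compact open subgroup. The Campbell--Hausdorff formula gives
$$\log(\exp Y\exp Y')-Y-Y'\in p^{4m-c}\Lambda\qquad(Y,Y'\in p^{2m}\Lambda)$$
with $c$ independent of $m$. So for $m$ large the formula
$$\psi_{m}(\exp Y)=\psi(p^{-3m}B(\xi,Y))$$
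defines a character of $K_{m}$. It satisfies $\psi_{m}\circ\theta=\psi_{m}^{-1}$, and it is trivial on $K_{m}\cap H$ because $B(\xi,\mfh)=0$.

Let $\mathcal{W}_{m}$ be the space of all functions $f$ on $X$ such that $f(k^{-1}x)=\psi_{m}(k)f(x)$ for $k\in K_{m}$.

\begin{proposition}\label{Propfinite}
For $m$ large, $\mathcal{W}_{m}$ is a non-zero finite dimensional subspace of $\mathcal{C}_{c}^{\infty}(X)$.
\end{proposition}

\begin{proof}
By the Mackey formula,
$$\mathcal{W}_{m}\cong\prod_{g\in K_{m}\backslash G/H}\mathrm{Hom}_{K_{m}\cap gHg^{-1}}(\psi_{m},1).$$
The trivial double coset contributes. If $g$ contributes, then $\psi(p^{-3m}B(\xi,\cdot))$ is trivial on $p^{2m}\Lambda\cap\mfh_{g}$. By duality,
$$\xi\in p^{m}\Lambda^{\vee}+\mfq_{g}.$$
For $m$ large we have $\xi+p^{m}\Lambda^{\vee}\subset U$. By Lemma \ref{lemdoucos}, only finitely many double cosets contribute.
\end{proof}

\subsection{Proof of Theorem \ref{Thmselfdual}}

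Let $\mathcal{H}$ be the Hecke algebra of $G$ and let $e\in\mathcal{H}$ be the self-adjoint idempotent attached to $\psi_{m}$. By Proposition \ref{Propfinite}, the $e\mathcal{H}e$-module $\mathcal{W}_{m}$ has a simple submodule $W$. We claim that $\pi_{m}=\mathcal{H}W\subset\mathcal{C}_{c}^{\infty}(X)$ is irreducible.

We have $e\pi_{m}=W$. So a subrepresentation $V$ of $\pi_{m}$ satisfies either $eV=W$ or $eV=0$. In the first case $V=\pi_{m}$. In the second case $V$ is orthogonal to $W$ in $L^{2}(X)$, hence to $\pi_{m}$, and $V=0$.

It remains to show that a given irreducible representation $\pi$ contains $\psi_{m}$ for only finitely many $m$. Choose $m_{0}$ with $\pi^{K_{m_{0}}}\neq0$. If $\pi$ contains $\psi_{m}$, then by irreducibility $\psi_{m}$ is trivial on $K_{m}\cap gK_{m_{0}}g^{-1}$ for some $g\in G$. By duality,
$$(\xi+p^{m}\Lambda^{\vee})\cap\Ad(g)\big(p^{3m-2m_{0}}\Lambda^{\vee}\big)\neq\emptyset.$$
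If this held for infinitely many $m$, then passing to the limit in characteristic polynomials would show that $\ad(\xi)$ is nilpotent. But $\xi$ is semisimple and non-zero. \qed

\section{The anisotropic torus theorem}

We say that a semisimple pair $(\bG,\theta)$ is \emph{elliptic} if it has a maximal $\theta$-split torus which is defined and anisotropic over $F$. This property is invariant under isogeny and restriction of scalars, and is stable under products.

\begin{theorem}[anisotropic torus theorem]\label{Thmtorus}
A semisimple pair with no exceptional factor is elliptic.
\end{theorem}

We first treat two families directly, and then reduce the general case to them.

\subsection{The case of types $C$ and $BC$}

\begin{proposition}\label{ProptypeC}
If $\Sigma$ has type $C_{r}$ or $BC_{r}$ with $r\geq1$, then the pair is elliptic. In particular, every pair of rank one is elliptic.
\end{proposition}

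\begin{proof}
First let $r=1$. Take $\xi\in\mfq$ with $B(\xi,\xi)\neq0$. Its semisimple part is non-zero, so by Proposition \ref{Proptori}.(1) and (2), $\xi$ spans a Cartan subspace. If $\beta$ is an indivisible root, then $B(\xi,\xi)=N\beta(\xi)^{2}$ for a positive integer $N$ which does not depend on $\xi$. The form $B$ is non-degenerate on $\mfq$ and $\dim\mfq\geq2$. By \S\ref{subsecforms}.(1), we may choose $\xi$ with $B(\xi,\xi)\notin NF^{\times2}$. Then $\beta(\xi)\notin F$, so the corresponding one-dimensional torus is anisotropic.

In general, take any maximal $\theta$-split $F$-torus. The longest roots of $\Sigma$ form a closed $\Gamma$-stable subsystem of type $A_{1}^{r}$. Their root spaces and $\mfl$ span a $\theta$-stable reductive subalgebra defined over $F$. Its derived algebra has rank $r$ as a pair, and its factors with $\theta\neq1$ are restrictions of scalars of pairs of rank one. So it contains the Lie algebra of an anisotropic $\theta$-split torus of dimension $r$.
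\end{proof}

\subsection{The case of inner forms of type $A$}

\begin{proposition}\label{ProptypeA}
Let $(\bG,\theta)$ be a non-exceptional basic pair of kind (I) or (II) such that $\bG_{1}$ is an inner form of type $A_{n-1}$. Then it is elliptic.
\end{proposition}

\begin{proof}
By Propositions \ref{PropCartan} and \ref{ProptypeC}, we may assume that $n\geq3$, and that $\theta$ is outer if the pair is of kind (I).

\emph{Kind (II).} The rank is $n-1$. Choose an extension $K/F$ of degree $n$ not containing $E$: we take it unramified if $E/F$ is ramified, and totally ramified otherwise.

If $\bH=\PGL_{1}(\mca)$, then $K$ embeds in $\mca$. The torus $(K\otimes E)^{\times}/E^{\times}$ is anisotropic and $\theta$-stable, and its $\theta$-split part has dimension $n-1$.

Otherwise $\bH$ is the projective unitary group of a hermitian form for $E/F$. For $c\in K^{\times}$, the hermitian form $\mathrm{tr}_{KE/E}(cx\overline{y})$ has determinant $\mrn_{K/F}(c)$ times a constant. Since $E\not\subset K$, local class field theory shows that both isometry classes are obtained in this way (compare \cite{Zou19}, \S5.3). For such a form, $K^{\times}/F^{\times}$ is an anisotropic $\theta$-split torus.

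\emph{Kind (I).} Here $\bG=\PGL_{1}(\mca)$ and $\theta(g)=\sigma(g)^{-1}$, where $\sigma$ is an $F$-linear involution of $\mca$. The rank is $n-1$ if $\sigma$ is orthogonal and $n/2-1$ if $\sigma$ is symplectic. So it suffices to find a subfield $K\subset\mca$, of degree $n$ or $n/2$ respectively, which is fixed pointwise by $\sigma$.

(a) Suppose that $\sigma$ is symplectic. Write $\mca=\mathrm{M}_{n/2}(F)\otimes D$ with $D$ a quaternion algebra, possibly split. All symplectic involutions of $\mca$ are conjugate, by \S\ref{subsecforms}.(3). So we may assume that $\sigma$ is the tensor product of the canonical involution of $D$ with the involution adjoint to the trace form of a field $K$ of degree $n/2$. This field has the required property.

(b) Suppose that $\sigma$ is adjoint to a quasi-split quadratic form. For later use we allow $n=2$ here. Let $K=F(x)$ have degree $n$, and let $s:K\rightarrow F$ be the linear form with $s(1)=1$ and $s(x^{i})=0$ for $0<i<n$. Multiplication by an element of $K$ is self-adjoint for the form $s(yz)$. This form is Witt equivalent to $\langle1\rangle$ if $n$ is odd, and to $\langle1,-\mrn_{K/F}(x)\rangle$ if $n$ is even (\cite{Sc}, chapter 2, \S5).

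It remains to see that $\mrn_{K/F}(x)$ can lie in any square class when $n$ is even. For the class of a uniformizer $d$, take $x^{n}=-d$. For the class of a unit, take $K$ unramified and use the density of generators in $K$. Thus we obtain every quasi-split form up to a scalar.

(c) In the remaining case $\sigma$ is orthogonal and $4\mid n$. Write $\mca=\mathrm{End}_{D}(V)$ as in \S\ref{subsecforms}.(4). By \S\ref{subsecforms}.(2) and (3), we have
$$V=V_{0}\perp(U\oplus U^{*}),$$
where $U$ and $U^{*}$ are totally isotropic and $\mathrm{End}_{D}(V_{0})$ has degree $4$. We claim that $V_{0}$ has a self-adjoint endomorphism $T$ with $T^{2}=e$ for some non-square $e\in F^{\times}$.

If $D=F$, then $V_{0}$ is the norm form of the quaternion division algebra. So it is the sum of two multiples of the norm form of a quadratic field. Choose $u$ in this field whose norm $e$ is not a square, and let $T$ be $y\mapsto u\overline{y}$ on each summand.

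If $D\neq F$, write $V_{0}=\langle x_{1},x_{2}\rangle$ with $x_{i}$ pure quaternions. The classes $x_{1}^{2}$ and $x_{2}^{2}$ are non-trivial, so there is $e$ with $(x_{1}^{2},e)=(x_{2}^{2},e)=-1$. Then there are pure quaternions $y_{i}$ with $y_{i}x_{i}=-x_{i}y_{i}$ and $y_{i}^{2}=e$, and we take $T=\mathrm{diag}(y_{1},y_{2})$.

Let $E=F(\sqrt{e})$. The algebra $\mathrm{End}_{D}(U)$ has even degree, so $E$ acts on $U$, and by adjunction on $U^{*}$. Together with $T$, this gives an embedding $E\subset\mca$ which is fixed pointwise by $\sigma$. As $E$ splits $D$, the centralizer of $E$ is $\mathrm{M}_{n/2}(E)$. The restriction of $\sigma$ to it is adjoint to the sum of a binary quadratic form and a hyperbolic one. We conclude by applying (b) over $E$.
\end{proof}

\subsection{The reduction step}

\begin{lemma}\label{lemhighest}
Let $(\bG,\theta)$ be a basic pair of kind (I) or (II), such that $\bG_{1}$ is neither of type $C$ nor an inner form of type $A$. Then there is a maximal $\theta$-split $F$-torus $\bS$ such that the highest root of $\Sigma$, for a suitable ordering, is fixed by $\Gamma$.
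\end{lemma}

\begin{proof}
Let $\bA$ be maximal among the tori which are $F$-split and $\theta$-split. It is non-trivial by Propositions \ref{Proptori}.(5) and \ref{PropKneser}.(3). Let $\bS\supset\bA$ be a maximal $\theta$-split $F$-torus. Choose a cocharacter $\nu$ of $\bA$ whose centralizer is $\bL_{A}=Z_{\bG}(\bA)$, and let $\mathfrak{u}\subset\mfg$ be its eigenspace of largest weight.

Choose a minimal parabolic $F$-subgroup inside the parabolic subgroup defined by $\nu$, with Levi factor $\bL_{0}\subset\bL_{A}$, and order the absolute roots compatibly. Over $\overline{F}$, the part of $\mathfrak{u}$ in each simple ideal of $\mfg$ is an irreducible $\bL_{A}$-module, generated by a highest root vector. By Proposition \ref{PropKneser}.(4), this vector is fixed by the derived group of $\bL_{0}$. An anisotropic $F$-simple factor of the derived group of $\bL_{A}$ lies in the derived group of $\bL_{0}$ and is normal in $\bL_{A}$. Hence it acts trivially on $\mathfrak{u}$.

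By the maximality of $\bA$ and Proposition \ref{Proptori}.(5), $\theta$ is trivial on the other simple factors of the derived group of $\bL_{A}$. So $\bS$ lies in the product of the centre of $\bL_{A}$ and the anisotropic factors. It therefore acts by a single character on the part of $\mathfrak{u}$ in each simple ideal.

For kind (II) there are two simple ideals. The weights of $\bS$ in them are the same, because $\theta$ exchanges the ideals and each set of weights is stable under negation. So in both cases exactly one root $\alpha\in\Sigma$ maximizes $\langle\alpha,\nu\rangle$. It is fixed by $\Gamma$, and it is the highest root for any ordering making $\nu$ dominant.
\end{proof}

Now let $\bS$ be a maximal $\theta$-split $F$-torus and let $\alpha\in\Sigma$ be fixed by $\Gamma$. Let $\alpha^{\perp}$ be the set of roots orthogonal to $\alpha$. We write $\bM_{\alpha}$ for the derived group of the centralizer of the coroot $\alpha^{\vee}$. We write $\bZ_{\alpha}$ for the identity component of the common kernel in $\bS$ of $\alpha$ and of the roots in $\alpha^{\perp}$. Then $\bS'=(\bS\cap\bM_{\alpha})^{\circ}$ is a maximal $\theta$-split torus of $\bM_{\alpha}$ with root system $\alpha^{\perp}$. The torus $\bZ_{\alpha}$ commutes with $\bM_{\alpha}$, and $\bZ_{\alpha}\bS'=(\ker\alpha)^{\circ}$.

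\begin{lemma}\label{lemcayley}
If $\bZ_{\alpha}$ is anisotropic and $(\bM_{\alpha},\theta)$ is elliptic, then $(\bG,\theta)$ is elliptic.
\end{lemma}

\begin{proof}
Let $\bS_{1}$ be an anisotropic maximal $\theta$-split torus of $\bM_{\alpha}$. Over $\overline{F}$ it is conjugate to $\bS'$ under $\bM_{\alpha}^{\theta}$. So $\bZ_{\alpha}\bS_{1}$ is conjugate to $(\ker\alpha)^{\circ}$ under $\bG^{\theta}$. The derived group of its centralizer is therefore a $\theta$-stable $F$-group, of rank one as a pair. By Proposition \ref{ProptypeC} it contains an anisotropic $\theta$-split torus $\bS_{2}$ of dimension one. The torus $\bZ_{\alpha}\bS_{1}\bS_{2}$ is anisotropic and $\theta$-split, and has the same dimension as $\bS$.
\end{proof}

\subsection{Proof of Theorem \ref{Thmtorus}}

We argue by induction on the rank, for all $F$ at once, and we may assume that the pair is basic. For kind (III) we take $\{(t,t^{-1})\mid t\in\bT\}$, where $\bT$ is an anisotropic maximal torus of $\bG_{1}$. By Propositions \ref{PropCartan}, \ref{ProptypeC} and \ref{ProptypeA}, we may then assume that Lemma \ref{lemhighest} applies and that $\Sigma$ is not of type $C$ or $BC$. Let $\alpha$ be the root given by that lemma. The possibilities are the following:
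$$\begin{array}{c|cccccccc}
\Sigma&A_{r}&B_{r}&D_{r}&E_{6}&E_{7}&E_{8}&F_{4}&G_{2}\\ \hline
\alpha^{\perp}&A_{r-2}&A_{1}\times B_{r-2}&A_{1}\times D_{r-2}&A_{5}&D_{6}&E_{7}&C_{3}&A_{1}
\end{array}$$
The torus $\bZ_{\alpha}$ is trivial unless $\Sigma$ has type $A_{r}$.

By Lemma \ref{lemcayley} and the induction hypothesis, it suffices to check that $\bZ_{\alpha}$ is anisotropic and that $\bM_{\alpha}$ has no exceptional factor. An exceptional basic pair has a root system of type $A_{k}$ with $k\geq2$ and $k\neq3$. Its multiplicities equal one, and the Galois group acts through the Weyl group. So the table settles all cases except $\Sigma=A_{r}$ with $r\geq2$ and $\Sigma=E_{6}$. In these cases $\bG_{1}$ has type $A$ or $E_{6}$.

\emph{Case 1: $\bG_{1}$ is an outer form.} Take a maximal $F$-torus containing $\bS$. Some $\gamma\in\Gamma$, fixing $E$ for kind (II), acts on the roots of $\bG_{1}$ as minus an element of the Weyl group. Then $\gamma$ acts on $\Sigma$ as $-w$ with $w\in W(\Sigma)$. For kind (I) this follows from Proposition \ref{Proptori}.(3). For kind (II) it holds because the roots of $\bG_{1}$ restrict bijectively to $\Sigma$.

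As $\gamma$ fixes $\alpha$, we have $w=s_{\alpha}w'$ with $w'\in W(\alpha^{\perp})$. Hence $\gamma$ acts by $-1$ on the cocharacters of $\bZ_{\alpha}$, which is thus anisotropic. It acts by $-w'$ on $\alpha^{\perp}$, and $-1$ is not in the Weyl group of type $A_{k}$ for $k\geq2$. So $\bM_{\alpha}$ has no exceptional factor.

\emph{Case 2: $\bG_{1}$ is an inner form of type $E_{6}$ and the pair is of kind (II).} Then $\Sigma=E_{6}$ and all multiplicities equal two, so $\bM_{\alpha}$ has no exceptional factor.

In the remaining cases $\bG$ is an inner form of type $E_{6}$ with an outer involution defined over $F$. Its class in $H^{2}(F,\mu_{3})\cong\mathbb{Z}/3\mathbb{Z}$ is then equal to its opposite, so $\bG$ is split.

\emph{Case 3: $\bG$ is split of type $E_{6}$ and $\Sigma=E_{6}$.} We keep the notation of the proof of Lemma \ref{lemhighest}. The Levi subgroup $\bL_{A}$ is split, so $\theta$ is trivial on its derived group. As $\bS\subset\bL_{A}$ is a maximal torus of $\bG$, it follows that $\bL_{A}=\bS$. Thus $\bS$ is split, and we may take any root as $\alpha$.

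Choose a Chevalley basis $(X_{\beta})$ whose Chevalley involution is $X_{\beta}\mapsto-X_{-\beta}$. Then $\theta(X_{\beta})=-\beta(t)X_{-\beta}$ for some $t\in S$. The involution of $\bM_{\alpha}$, which is split of type $A_{5}$, is adjoint to a form $q=\langle a_{1},\dots,a_{6}\rangle$. If $\beta=e_{i}-e_{j}$ is a root of $\bM_{\alpha}$, then $a_{i}a_{j}=\beta(t)$ in $\mcq$. In Bourbaki's numbering, with $\alpha$ the highest root, the roots $e_{1}-e_{2}$, $e_{3}-e_{4}$, $e_{5}-e_{6}$ are $\alpha_{1}$, $\alpha_{4}$, $\alpha_{6}$, and
$$\alpha+\alpha_{1}+\alpha_{4}+\alpha_{6}=2(\alpha_{1}+\alpha_{2}+\alpha_{3}+2\alpha_{4}+\alpha_{5}+\alpha_{6}).$$
So the signed discriminant of $q$ is $-\alpha(t)$. This holds for every root $\alpha$, since the Weyl group permutes the roots transitively.

If $-\alpha(t)$ is a non-square for some $\alpha$, we choose that root, and $q$ is quasi-split by \S\ref{subsecforms}.(2). Otherwise $\beta(t)=-1$ in $\mcq$ for every root $\beta$. Applying this to two roots and their sum, we see that $-1$ is a square and that all the $a_{i}$ have the same class. Then $q$ is split. In both cases $\bM_{\alpha}$ is not exceptional.

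\emph{Case 4: $\bG$ is split of type $E_{6}$ and $\Sigma=A_{2}$.} Here we argue directly. Since $\bG^{\theta}=F_{4}$, Proposition \ref{PropKneser}.(2) shows that all such involutions are $G$-conjugate. So we may take $\mfg=\mathrm{Der}(\mathcal{J})\oplus\mathcal{J}_{0}$ and $\mfq=\mathcal{J}_{0}$, where $\mathcal{J}$ is the split Albert algebra and the space $\mathcal{J}_{0}$ of elements of trace zero acts on $\mathcal{J}$ by multiplication. The algebra $\mathcal{J}$ contains the Jordan algebra $\mathrm{M}_{3}(F)$, hence a cubic field $K$. The space $K\cap\mathcal{J}_{0}$ is a Cartan subspace, whose roots are the halves of the differences of the three embeddings of $K$. Its torus is isogenous to the norm one torus of $K$, which is anisotropic. \qed

\begin{proof}[Proof of Theorem \ref{Thmcusp}]
The adjoint pair is elliptic by Theorem \ref{Thmtorus}. We apply Theorem \ref{Thmselfdual} and Lemma \ref{lemadjoint}.
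\end{proof}

\section{The exceptional case}

\subsection{Square integrability}

The following result is due to Kato--Takano \cite{KT10}. We include a proof, to make clear that $p=2$ is allowed. It uses the polar decomposition of Benoist--Oh (\cite{BO}, Theorem 1.1): there are a compact set $\Omega\subset G$ and finitely many $F$-split and $\theta$-split tori $\bA_{i}$ such that $G=\bigcup_{i}\Omega A_{i}G^{\theta}$.

\begin{proposition}\label{PropL2}
Let $\bG$ be adjoint, let $H=G^{\theta}$ and let $\pi$ be an irreducible square integrable representation of $G$. If $\mathrm{Hom}_{H}(\pi,1)\neq0$, then $\pi$ belongs to the discrete series of $G/H$.
\end{proposition}

\begin{proof}
Let $0\neq\lambda\in\mathrm{Hom}_{H}(\pi,1)$. We must show that $g\mapsto\lambda(g^{-1}v)$ lies in $L^{2}(G/H)$ for every smooth vector $v$. Let $\bA$ be one of the $\bA_{i}$ and let $A^{0}=\{\nu(\varpi)\mid\nu\in X_{*}(\bA)\}$. By the polar decomposition, it suffices to prove that for every $v$ and arbitrarily small compact open subgroups $K$,
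\begin{equation}\label{eqL2}
\sum_{a\in A^{0}}|\lambda(a^{-1}v)|^{2}\,\vol(KaH/H)<\infty.
\end{equation}

Let $\mfk$ be a $\theta$-stable lattice which is the sum of its intersections with the weight spaces of $\bA$. We scale it so that $[\mfk,\mfk]\subset p^{2}\mfk$ and $K=\exp\mfk$ is a subgroup fixing $v$. For $a\in A^{0}$, let $\mathfrak{p}$ be the sum of the weight spaces with $|\beta(a)|\leq1$. Then $\exp(\mfk\cap\mathfrak{p})$ fixes $a^{-1}v$. Writing $Y=(Y+\theta Y)-\theta Y$ for $Y$ in the other weight spaces, we get $\mfk=(\mfk\cap\mfh)+(\mfk\cap\mathfrak{p})$. By successive approximation, $K=(K\cap H)\exp(\mfk\cap\mathfrak{p})$. Hence
$$\lambda(a^{-1}v)=\langle a^{-1}v,v^{\vee}\rangle,$$
where the smooth linear form $v^{\vee}$ is the average of $\lambda$ over $K$.

With constants independent of $a$, we also have
$$\vol(KaH/H)=\frac{\vol(K)}{\vol_{H}(H\cap a^{-1}Ka)}\leq c\,[K:K\cap a^{-1}Ka]=c'\,\vol(KaK).$$
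The double coset $KaK$ determines the elementary divisors of $\Ad(a)$ with respect to $\mfk$, so it contains at most $(\dim\mfg)!$ elements of $A^{0}$. Thus (\ref{eqL2}) is bounded by a multiple of $\int_{G}|\langle g^{-1}v,v^{\vee}\rangle|^{2}dg$, which is finite.
\end{proof}

\subsection{Linear forms on the Steinberg representation}

Let $V$ be a space of dimension $m$ over $D$ with a form $h$, as in \S\ref{subsecforms}.(4). Let $G=\PGL_{D}(V)$, and let $H=G^{\theta}$ be the image of the group of similitudes of $h$.

The \emph{class} of a non-isotropic vector $v$ is the image in $\mcq$ of $h(v,v)$ if $D=F$, and of $h(v,v)^{2}$ if $D\neq F$. It depends only on the line $vD$.

\begin{lemma}\label{lemplane}
A non-degenerate plane contains vectors of at least two classes. If $D=F$ and $p=2$, it contains vectors of at least four classes.
\end{lemma}

\begin{proof}
For $D=F$ this is \S\ref{subsecforms}.(1). For $D\neq F$, write the plane as $\langle x_{1},x_{2}\rangle$ and let $\delta=x_{1}^{2}x_{2}^{2}\in\mcq$. For any class $d\notin\{1,\delta\}$, there are pure quaternions $y_{1},y_{2}$ with squares in $d$ and $d\delta$. By \S\ref{subsecforms}.(3), the plane is isometric to $\langle y_{1},y_{2}\rangle$.
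\end{proof}

Let $\mcf$ be the space of full flags $V_{1}\subset\dots\subset V_{m}=V$. If all the $V_{k}$ are non-degenerate, the \emph{type} of the flag is $a=(a_{1},\dots,a_{m})\in\mcq^{m}$, where $a_{k}$ is the class of the line $V_{k}\cap V_{k-1}^{\perp}$. We regard a function $\phi$ on $\mcq^{m}$ as a bounded function on $\mcf$, extended by zero to the other flags. We write $\mathbf{1}_{a}$ for the characteristic function of $a$.

The Steinberg representation $\St$ is irreducible, selfdual and square integrable \cite{Bo}. We realize it as the space of smooth measures on $\mcf$ whose direct image vanishes under each of the maps forgetting one $V_{k}$ with $k<m$. Put
$$\ell_{\phi}(\mu)=\int_{\mcf}\phi\,d\mu\qquad(\mu\in\St).$$
Note that $\ell_{\phi}=0$ if the function $\phi$ on $\mcf$ does not depend on some $V_{k}$ with $k<m$.

We call a basis $e=(e_{1},\dots,e_{m})$ of $V$ \emph{generic} if each of its subsets spans a non-degenerate subspace. For a permutation $w$, let $\mcf_{w}(e)$ be the flag defined by $e_{w(1)},\dots,e_{w(m)}$. We put
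$$[\phi,e]=\sum_{w\in\mathfrak{S}_{m}}\mathrm{sgn}(w)\,\phi(\mcf_{w}(e)).$$

\begin{lemma}\label{lemapartment}
If $[\phi,e]\neq0$ for a generic basis $e$, then $\ell_{\phi}\neq0$.
\end{lemma}

\begin{proof}
The alternating sum of the Dirac measures at the flags $\mcf_{w}(e)$ has zero direct image under each forgetful map. Its average $\mu$ over a compact open subgroup therefore lies in $\St$. The function $\phi$ is constant near each $\mcf_{w}(e)$, so $\ell_{\phi}(\mu)=[\phi,e]$ if the subgroup is small enough.
\end{proof}

\begin{lemma}\label{lemlift}
Let $f\in V$ have class $a_{1}$, and let $e'=(e_{2}',\dots,e_{m}')$ be a generic basis of $f^{\perp}$. Let $C=\{a_{1}\}$. If $D=F$ and $p=2$, we also allow $C=\{a_{1},-a_{1}\}$. Then there is a generic basis $e$ of $V$ such that
$$[\phi,e]=[\phi(a_{1},\cdot),e']$$
for every $\phi$ supported on the types whose first entry lies in $C$.
\end{lemma}

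\begin{proof}
By Lemma \ref{lemplane}, the plane spanned by $f$ and $e_{j}'$ contains a vector whose class is not in $C$. After scaling, it has the form $e_{j}=e_{j}'+ft_{j}$ with $t_{j}\in D$. This is an open condition on $t_{j}$.

Put $e_{1}=f$. The subsets of $e$ containing $e_{1}$ span non-degenerate subspaces, since $e'$ is generic. For the other subsets, non-degeneracy is the non-vanishing of a polynomial in the $t_{j}$ which is non-zero at $0$. So after a small change of the $t_{j}$, the basis $e$ is generic.

If $w(1)\neq1$, then $\phi(\mcf_{w}(e))=0$. If $w(1)=1$, then the type of $\mcf_{w}(e)$ is $a_{1}$ followed by the type of $\mcf_{w}(e')$.
\end{proof}

Applying Lemma \ref{lemlift} repeatedly to an orthogonal basis, we obtain:
\begin{equation}\label{eqtype}
\text{if $a$ is the type of a flag, then $[\mathbf{1}_{a},e]=1$ for some generic basis $e$.}
\end{equation}

\begin{proposition}\label{Propeven}
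Suppose that $D=F$, that $m\equiv2\pmod4$ and that $h$ is not quasi-split. Then there is a function $\phi$ such that $\phi(-a)=\phi(a)$ for all $a$ and $\ell_{\phi}\neq0$.
\end{proposition}

\begin{proof}
If $-1$ is a square, this follows from (\ref{eqtype}) and Lemma \ref{lemapartment}. So we assume that it is not.

If $p=2$, let $a$ be the type of a flag and let $\phi=\mathbf{1}_{a}+\mathbf{1}_{-a}$. We apply (\ref{eqtype}) to the orthogonal complement of the first line of the flag, and then Lemma \ref{lemlift} with $C=\{a_{1},-a_{1}\}$. This gives $[\phi,e]=1$.

Now let $p\neq2$. The plane $\langle c,c\rangle$ is anisotropic, and its flags have exactly the two types $(c,c)$ and $(-c,-c)$. In particular $\mathbb{H}\perp\mathbb{H}\cong\langle1,1,1,1\rangle$. The form $h$ is the sum of $\langle1,1,\varpi,\varpi\rangle$ and an odd number of hyperbolic planes. Hence
$$h\cong\langle c_{1},c_{1}\rangle\perp\dots\perp\langle c_{s},c_{s}\rangle\perp\mathbb{H},$$
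where $s=(m-2)/2$ is even. Put $b=(c_{1},c_{1},\dots,c_{s},c_{s})$ and
$$\phi=\mathbf{1}_{(b,1,-1)}+\mathbf{1}_{(-b,-1,1)}.$$

Suppose that two types have $(c,c)$ and $(-c,-c)$ respectively in the positions $2i-1$ and $2i$, and agree elsewhere. The sum of their characteristic functions does not depend on $V_{2i-1}$, so the two linear forms are opposite. Using this $s$ times, we get $\ell_{\phi}=\ell_{\phi'}$, where
$$\phi'=\mathbf{1}_{(b,1,-1)}+\mathbf{1}_{(b,-1,1)}.$$

Let $e'$ be a basis of $\mathbb{H}$ whose vectors have classes $1$ and $\varpi$. Its two flags have types $(1,-1)$ and $(\varpi,-\varpi)$, so $[\mathbf{1}_{(1,-1)}+\mathbf{1}_{(-1,1)},e']=1$. Applying Lemma \ref{lemlift} $2s$ times, we find a generic basis $e$ with $[\phi',e]=1$. We conclude by Lemma \ref{lemapartment}.
\end{proof}

\subsection{Proof of Theorem \ref{Thmst}}

We may assume that the pair is basic and that $H=G^{\theta}$. A similitude with multiplier $\lambda$ multiplies the type of a flag by $\lambda$ if $D=F$, and preserves it if $D\neq F$.

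If $D=F$ and $m$ is odd, every multiplier is a square. So in this case, and also when $D\neq F$, the linear form $\ell_{\mathbf{1}_{a}}$ is $H$-invariant. It is non-zero for the type $a$ of any flag, by (\ref{eqtype}) and Lemma \ref{lemapartment}.

Otherwise Proposition \ref{Propeven} applies. Decompose its function $\phi$ under the scaling action of $\mcq$. We obtain a character $\chi$ of $\mcq$ with $\chi(-1)=1$ and a function $\phi_{\chi}$ such that
$$\phi_{\chi}(\lambda a)=\chi(\lambda)\phi_{\chi}(a)\quad\text{and}\quad\ell_{\phi_{\chi}}\neq0.$$
A similitude $g$ with multiplier $\lambda$ has $\det g=\pm\lambda^{m/2}$. Since $m/2$ is odd, $\chi(\det g)=\chi(\lambda)$. Since $m$ is even, $\chi\circ\det$ is a character of $G$. So $\ell_{\phi_{\chi}}$ is a non-zero $H$-invariant linear form on $\St\otimes(\chi\circ\det)$.

In all cases we conclude by Proposition \ref{PropL2}. \qed

\subsection{Proof of Theorem \ref{Thmmain}}

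By Lemma \ref{lemadjoint}, it remains to find a discrete series when $\bG$ is adjoint and $H=G^{\theta}$. Then $L^{2}(G/H)$ is the tensor product of the spaces attached to the factors. A factor on which $\theta$ is trivial contributes the trivial representation. Every other factor has a discrete series, by Theorem \ref{Thmst} if it is exceptional and by Theorem \ref{Thmcusp} if it is not. \qed

\begin{remark}\label{remexample}
Let $p\neq2$, let $G=\PGL_{3}(F)$ and let $H=\mathrm{SO}_{3}$ be anisotropic. Since $H$ is compact, a relatively cuspidal representation would have compactly supported matrix coefficients. It would thus be a supercuspidal representation of $\mathrm{GL}_{3}(F)$ distinguished by a non-split orthogonal group. By \cite{Zou20}, Theorem 1.1, in odd degree only split orthogonal groups distinguish supercuspidal representations. So $G/H$ has no relatively cuspidal representation, and by Theorem \ref{Thmselfdual} the pair is not elliptic. Hence the hypothesis on exceptional factors cannot be dropped from Theorems \ref{Thmcusp} and \ref{Thmtorus}.
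\end{remark}

\end{document}
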